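\documentclass[11pt]{amsproc}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{restateA}{Theorem~\ref{thm:invariance}}
\newtheorem*{restateB}{Theorem~\ref{thm:sharp}}
\newtheorem*{restateC}{Theorem~\ref{thm:complete-graph}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\He}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Aut}{\mathrm{Aut}}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\tr}{tr}

\title{Property~(T) for groups acting on buildings, and Hecke algebra positivity}
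\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every unitary module over the Iwahori--Hecke algebra of a locally finite regular building extends to a positive definite kernel on the building. Consequently, property~(T) and the Haagerup property of a cocompact group depend only on the Coxeter type and the thickness.
By extending a Lorentzian module we prove a converse to the spectral criterion that goes back to Garland: in rank at most five, and in every rank if the diagram has no odd label, property~(T) holds if and only if an explicit matrix is positive definite.
As applications, we find simply laced Kac--Moody groups without property~(T), with the exact threshold for complete graphs, and we show that every cocompact lattice on a hyperbolic building with compact simplicial chambers has either property~(T) or the Haagerup property.
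\end{abstract}

\maketitle

\section{Introduction}

Kazhdan's property~(T) can be certified by a finite calculation.
Ozawa \cite{O} proved that a spectral gap of the group Laplacian is always witnessed by a sum of squares in the group ring. Nitsche \cite{N} identified the dual of the resulting semidefinite program as a search for harmonic cocycles that are defined on a finite part of the group.
The two sides are not equally conclusive. A witness proves property~(T), but a partial harmonic cocycle proves nothing, because it need not extend. For $\Aut(F_4)$, for instance, no witness was found on the ball of radius two, and yet one exists on a larger support \cite{N}.
So when a local criterion fails, one usually does not learn whether the group lacks property~(T) or the criterion is too weak.

In this article we prove an extension theorem that addresses this problem for groups acting on buildings, the setting in which local criteria first appeared.
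Let $\Delta$ be a building of type $(W,S)$, with $S$ finite, in which every $s$-panel has $q_s+1$ chambers, $2\leq q_s<\infty$.
We say that $G$ acts \emph{geometrically} on $\Delta$ if $G$ is a unimodular locally compact group that acts by type-preserving automorphisms, with compact open stabilizers and finitely many orbits on chambers. Examples are cocompact lattices and complete Kac--Moody groups over finite fields.
For $s\neq t$ put $\lambda_{st}=0$ if $m_{st}=2$, put $\lambda_{st}=1$ if $m_{st}=\infty$, and otherwise put
\begin{equation}\label{eqn:lambda}
\lambda_{st}=\sqrt{\frac{q_s+q_t+2\sqrt{q_sq_t}\cos(2\pi/m_{st})}{(q_s+1)(q_t+1)}}.
\end{equation}
The \emph{cosine matrix} $C$ of $\Delta$ has entries $C_{ss}=1$ and $C_{st}=-\lambda_{st}$.

Garland's method \cite{Ga} was developed by \.Zuk \cite{Z}, Ballmann--\'Swi\k{a}tkowski \cite{BS} and Dymara--Januszkiewicz \cite{DJ} into a proof of property~(T) for buildings with all $m_{st}$ finite and large thickness. Its sharpest form, due to Ershov--Jaikin-Zapirain \cite{EJ}, Kassabov \cite{K} and Grinbaum-Reizes--Oppenheim \cite{GO}, gives property~(T) whenever $C$ is positive definite.
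In the other direction, property~(T) fails for infinite Coxeter groups \cite{BJS} and when some $m_{st}$ is infinite (see \cite{DJ}). Individual triangle groups have been decided by computer \cite{CCKW}. To our knowledge there has been no general result for finite $m_{st}$ and small thickness.

\medskip

Our main tool is Theorem~\ref{thm:extension}. It says that a module over the Hecke algebra of $\Delta$, with an invariant form that is positive in the directions of the spherical residues, induces a form on all of $\Delta$ with no new negative directions.
For positive definite modules and the buildings of split $p$-adic groups this is essentially the unitarity criterion of Barbasch and Moy \cite{BM1,BM2} (see also \cite{BC}), whose proof uses the Kazhdan--Lusztig classification.
Our proof is elementary and needs no group. It shells the building along CAT(0) balls. Convexity has been used in a related way to construct resolutions of $p$-adic representations \cite{SS,MS,BeS}.
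The first consequence is that the group and the building are irrelevant for property~(T).

\begin{restateA}
Let $G$ act geometrically on $\Delta$. Whether $G$ has property~(T), and whether it has the Haagerup property, depends only on $(W,S)$ and the numbers $q_s$.
\end{restateA}

In Section~\ref{sec:converse} we apply the extension theorem to the reflection module of Curtis--Iwahori--Kilmoyer \cite{CIK}, in the range where its form is Lorentzian. This maps $\Delta$ into an infinite-dimensional real hyperbolic space and gives a converse to the spectral criterion.

\begin{restateB}
Let $G$ act geometrically on $\Delta$. Assume that $C$ has at most one negative eigenvalue, which is automatic for $|S|\leq 5$, or that no $m_{st}$ with $s\neq t$ is odd. Then $G$ has property~(T) if and only if $C$ is positive definite.
\end{restateB}

We also show that for positive definite $C$ the spectral gap is exactly the smallest eigenvalue of $C$. So in all these cases a larger support cannot improve on the witness that comes from the residues of rank two. We do not know whether the additional assumption in the theorem can be dropped (Question~\ref{q:open}).

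\medskip

The best-known groups acting on non-affine buildings are the Kac--Moody groups over finite fields. In the simply laced case they have property~(T) over large fields \cite{DJ}, and we know of no earlier example in which it fails.

\begin{restateC}
Let $n\geq 4$. The split Kac--Moody group over $\F_q$ whose diagram is the complete graph on $n$ vertices has property~(T) if and only if $q\geq (n-1)^2-2$.
\end{restateC}

Finally, in Section~\ref{sec:hyperbolic} we treat buildings whose chambers are compact simplices. There the sign of $\det C$ decides between property~(T) and the Haagerup property.

\section{The Hecke algebra perspective}

\subsection{Preliminaries on buildings and Hecke algebras}
We refer to \cite{AB} for buildings and to \cite{P} for their Hecke algebras.
We regard $\Delta$ as its set of chambers, with Weyl distance $\delta\colon\Delta\times\Delta\to W$. The length function on $W$ is $\ell$. A subset $J\subset S$, or a residue of type $J$, is \emph{spherical} if $W_J$ is finite. If $m_{st}$ is odd, then $q_s=q_t$.

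For a residue $R$ and a chamber $d$ there is a \emph{gate} $d'=\proj_Rd\in R$ such that
\begin{equation}\label{eqn:gate}
\delta(c,d)=\delta(c,d')\,\delta(d',d),\quad\text{with lengths adding,}\qquad\text{for all }c\in R.
\end{equation}
Every apartment that contains $d$ and meets $R$ contains $d'$.

For a reduced word $w=s_1\cdots s_r$, each chamber has $q_w=q_{s_1}\cdots q_{s_r}$ chambers at Weyl distance $w$. The averaging operators
\[(A_wF)(c)=q_w^{-1}\sum_{\delta(c,d)=w}F(d)\]
on functions on $\Delta$ form a basis of the real \emph{Hecke algebra} $\He$. This algebra is presented by the generators $A_s$, the braid relations, and the relations
\[A_s^2=q_s^{-1}+(1-q_s^{-1})A_s.\]
In particular it depends only on $(W,S)$ and $q=(q_s)$. We have $A_vA_w=A_{vw}$ when lengths add, and the convex hull of the $A_w$ is closed under multiplication. The involution of $\He$ is $A_w^*=A_{w^{-1}}$.

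The average over $s$-panels is the idempotent $P_s=(1+q_sA_s)/(1+q_s)$. We put
\[Q_s=1-P_s,\qquad\text{so that}\qquad A_s=1-(1+q_s^{-1})Q_s,\]
and we call $L=\sum_{s\in S}Q_s$ the \emph{Laplacian}.

Let $R$ be a spherical residue of type $J$. The subalgebra $\He_J$ spanned by the $A_w$, $w\in W_J$, acts faithfully on $\ell^2(R)$, and the involution becomes transposition. The projection onto the constant functions is a central self-adjoint idempotent $P_J\in\He_J$. It satisfies $A_wP_J=P_J$ for $w\in W_J$, and $1-P_J\in\sum_{s\in J}Q_s\He_J$.

A \emph{Hermitian module} is an $\He$-module $M$ with a symmetric bilinear form for which every $A_s$ is self-adjoint. It is a \emph{Hilbert module} if the form makes $M$ a real Hilbert space. It is \emph{locally positive} if the form is positive semidefinite on $(1-P_J)M$ for every spherical $J$. Hilbert modules are locally positive.

\subsection{The cosine matrix and reflection modules}
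Let $m=m_{st}$ be finite. The irreducible representations of $\He_{\{s,t\}}$ have dimension one or two \cite[Theorem 8.3.1]{GP}. The two-dimensional ones are indexed by the integers $1\leq j<m/2$. In them $Q_s$ and $Q_t$ have rank one, and
\begin{equation}\label{eqn:dihedral}
\tr(Q_sQ_t)=\frac{q_s+q_t+2\sqrt{q_sq_t}\cos(2\pi j/m)}{(q_s+1)(q_t+1)}.
\end{equation}
The largest of these values is $\lambda_{st}^2$. We write $C_J$ for the principal submatrix of $C$ indexed by $J$.

\begin{lemma}\label{lem:cosine}\leavevmode
\begin{enumerate}
\item If $\mu$ is the smallest eigenvalue of $C$, then $L^2\geq\mu L$ on every Hilbert module.
\item If $J$ is spherical, then $C_J$ is positive definite.
\item Let $J\subset S$ be such that $m_{st}$ is even or infinite for all $s\in J$, $t\notin J$. Let $M$ be a space with a symmetric bilinear form, and let $(e_s)_{s\in J}$ be vectors in $M$ with Gram matrix $C_J$. Put $e_t=0$ for $t\notin J$. Then $Q_sv=\langle v,e_s\rangle e_s$ makes $M$ a locally positive Hermitian module.
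\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{1)} This is the known spectral criterion. We claim that
\[\langle Q_sv,Q_tv\rangle\geq-\lambda_{st}\|Q_sv\|\,\|Q_tv\|.\]
For $m_{st}=\infty$ this is the Cauchy--Schwarz inequality. Otherwise decompose the module under $\He_{\{s,t\}}$. The one-dimensional types contribute non-negative terms, and on the others $\|Q_sQ_t\|\leq\lambda_{st}$ by Equation~\ref{eqn:dihedral}. This proves the claim, and hence
\[\|Lv\|^2\geq\sum_{s,t}C_{st}\|Q_sv\|\,\|Q_tv\|\geq\mu\sum_s\|Q_sv\|^2=\mu\langle Lv,v\rangle.\]

\textbf{2)} Let $3\leq m_{st}<\infty$ and put $a=\sqrt{q_s}$, $b=\sqrt{q_t}$, $\phi=\pi/m_{st}$. The inequality $\lambda_{st}\leq\cos\phi$ is equivalent to
\[(a-b)^2\sin^2\phi\leq(ab-1)^2\cos^2\phi.\]
This holds for $m_{st}=3$ because $a=b$. It holds for $m_{st}\geq4$ because $|a-b|\leq ab-1$ and $\sin\phi\leq\cos\phi$. So for $0\neq y\in\R^J$ we get $y^{\mathsf T}C_Jy\geq-\sum_{s,t}\cos(\pi/m_{st})|y_s||y_t|$, where $m_{ss}=1$. The right side is positive because $W_J$ is finite.

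\textbf{3)} Each $Q_s$ is a self-adjoint idempotent, which gives the quadratic relations. Let $m_{st}$ be finite. If $s,t\notin J$, then $A_s=A_t=1$. If $s\in J$ and $t\notin J$, then $A_t=1$, and the braid relation holds because $m_{st}$ is even.

If $s,t\in J$, then $e_s,e_t$ span a positive definite plane by part 2), and $A_s,A_t$ are the identity on its orthogonal complement. On the plane they commute if $m_{st}=2$. Otherwise $Q_s,Q_t$ are rank one idempotents with $\tr(Q_sQ_t)=\lambda_{st}^2\in(0,1)$. Such a pair is determined up to conjugacy by this trace, so we obtain the representation with $j=1$.

Finally, for spherical $K$ the space $(1-P_K)M$ lies in the span of the $e_s$ with $s\in K\cap J$. This span is positive definite by part 2).
\end{proof}

\section{Extending positive forms}\label{sec:extension}

\subsection{Shelling by spherical residues}
We use the Davis realization $X$ of $\Delta$, see \cite[Chapters 12 and 18]{D} or \cite[Chapter 12]{AB}. It has the following properties.
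\begin{itemize}
\item $X$ is a CAT(0) space. It is covered by compact sets $|c|$, $c\in\Delta$, and every ball meets only finitely many of them.
\item For each $z\in X$, the chambers $c$ with $z\in|c|$ form a spherical residue $R(z)$.
\item Apartments are convex. In an apartment, each wall is the fixed set of an isometric reflection and bounds two closed convex half-spaces. A chamber is the intersection of the half-spaces that contain it and are bounded by its own $|S|$ walls.
\end{itemize}

\begin{lemma}\label{lem:shelling}
For every chamber $o$ there are finite sets $\{o\}=D_0\subset D_1\subset\cdots$ with union $\Delta$, and spherical residues $R_k$, such that
\[D_{k+1}=D_k\cup R_k\qquad\text{and}\qquad\proj_{R_k}(D_k)\subset D_k.\]
\end{lemma}

\begin{proof}
Fix $b\in|o|$ and let $r(c)$ be the distance from $b$ to $|c|$. Given $D_k\neq\Delta$, choose $c\notin D_k$ for which $r_k=r(c)$ is minimal. Choose $z\in|c|$ at distance $r_k$ from $b$, and put $R_k=R(z)$.
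The numbers $r_k$ do not decrease, and the sets $D_k$ exhaust $\Delta$. By construction,
\[\{d\mid r(d)<r_k\}\subset D_k\subset\{d\mid r(d)\leq r_k\}.\]

Let $d\in D_k$ and $d'=\proj_{R_k}d$. If $d\in R_k$, then $d'=d$. Otherwise choose $p\in|d|$ at distance at most $r_k$ from $b$. Then $p\neq z$. By the CAT(0) inequality, every interior point of the segment $[z,p]$ has distance less than $r_k$ from $b$. So it suffices to show that $|d'|$ contains an initial piece of this segment, for then $r(d')<r_k$.

Take an apartment that contains $c$ and $d$. It also contains $d'$ and $[z,p]$. Consider a wall of $d'$, and the chamber $d''$ that is adjacent to $d'$ across it.
If the wall contains $z$, then $d''\in R_k$. By Equation~\ref{eqn:gate}, $d''$ is farther from $d$ than $d'$ is, so $d$ and $d'$ lie on the same side of the wall. By convexity, all of $[z,p]$ lies in the closed half-space of $d'$.
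If the wall does not contain $z$, then $z$ lies in the interior of that half-space, and so does an initial piece of $[z,p]$.
Intersecting over the walls of $d'$ proves the claim.
\end{proof}

\subsection{The extension theorem}
Let $M$ be a Hermitian module. For $D\subset\Delta$ let $\V(D)$ be the space of finitely supported functions $\Delta\to M$ with support in $D$. We write $v_c$ for the function with value $v$ at $c$ and $0$ elsewhere. The symmetric bilinear form
\[B(f,g)=\sum_{c,d\in\Delta}\big\langle f(c),A_{\delta(c,d)}\,g(d)\big\rangle\]
on $\V(\Delta)$ is invariant under all type-preserving automorphisms. We first study it on a single spherical residue.

\begin{lemma}\label{lem:local}
Let $M$ be locally positive, let $R$ be a spherical residue and let $\emptyset\neq D\subset R$. Every $h\in\V(R)$ can be written as $h=h'+n$ with
\[h'\in\V(D),\qquad B(n,\V(D))=0,\qquad B(n,n)\geq0.\]
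\end{lemma}

\begin{proof}
Let $J$ be the type of $R$. Let $\mathcal A$ be the algebra of $R\times R$ matrices over $\He_J$. It acts on $\V(R)=M^R$, and we regard it as a $*$-algebra of operators on $\ell^2(R)\otimes\ell^2(R)$. Put $\kappa=(A_{\delta(c,d)})_{c,d\in R}\in\mathcal A$, so that $B(f,g)=\sum_c\langle f(c),(\kappa g)(c)\rangle$.

We claim that $\kappa$ is a positive operator. Let $E_{cd}$ be the matrix units on $\ell^2(R)$. The operator $E=(E_{cd})_{c,d\in R}$ is positive of rank one. For the Hilbert--Schmidt inner product the $A_w$, $w\in W_J$, are orthogonal, with squared norms $|R|/q_w$. Hence the orthogonal projection of $E_{cd}$ to $\He_J$ is $A_{\delta(c,d)}/|R|$, and the orthogonal projection of $E$ to $\mathcal A$ is $\kappa/|R|$. Let $\Pi\in\mathcal A$ be the spectral projection of $\kappa$ for the negative eigenvalues. Then $\tr(\kappa\Pi)=|R|\tr(E\Pi)\geq0$, which forces $\Pi=0$.

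Thus $\kappa=y^2$ for a self-adjoint $y\in\mathcal A$. Let $p\in\mathcal A$ be the coordinate projection onto $D$. Let $\theta$ be the inverse of $p\kappa p$ on its range, extended by zero on its kernel. Then $\theta\in\mathcal A$ and $\theta=p\theta p$. The operators $py$ and $p\kappa p=(py)(py)^*$ have the same range, so $p\kappa\theta\kappa=p\kappa$.

Put $h'=\theta\kappa h\in\V(D)$ and $n=h-h'$. Then $p\kappa n=0$, and so $B(n,\V(D))=0$.

It remains to estimate $B(n,n)$. Write $n=n^0+n^+$, where $n^0(c)=P_Jn(c)$. The two summands are $B$-orthogonal. On $P_JM$ all entries of $\kappa$ act as the identity. So $p\kappa n^0=0$ means that $\sum_cn^0(c)=0$, and hence $B(n^0,n^0)=0$. The entries of $yn^+$ lie in $(1-P_J)M$, and therefore
\[B(n^+,n^+)=\sum_{c\in R}\big\langle(yn^+)(c),(yn^+)(c)\big\rangle\geq0.\qedhere\]
\end{proof}

\begin{theorem}\label{thm:extension}
Let $M$ be a locally positive Hermitian module and let $o$ be a chamber. For $f\in\V(\Delta)$ put $\bar f=\sum_dA_{\delta(o,d)}f(d)\in M$. Then
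\[B(f,f)\geq\langle\bar f,\bar f\rangle.\]
In particular, if $M$ is a Hilbert module, then $B$ is positive semidefinite.
\end{theorem}

\begin{proof}
We prove the inequality on $\V(D_k)$ by induction on $k$, with $D_k$ and $R_k$ as in Lemma~\ref{lem:shelling}. On $\V(D_0)$ it is an equality.

Let $f\in\V(D_{k+1})=\V(D_k)+\V(R_k)$. The set $D=D_k\cap R_k$ is non-empty, since it contains $\proj_{R_k}o$. By Lemma~\ref{lem:local} we can write $f=g+n$ with $g\in\V(D_k)$, $n\in\V(R_k)$, $B(n,\V(D))=0$ and $B(n,n)\geq0$.

Let $d\in D_k$ and $v\in M$. The gate $d'=\proj_{R_k}d$ lies in $D$, and Equation~\ref{eqn:gate} gives $A_{\delta(c,d)}=A_{\delta(c,d')}A_{\delta(d',d)}$ for all $c\in R_k$. Hence
\[B(n,v_d)=B\big(n,(A_{\delta(d',d)}v)_{d'}\big)=0.\]
So $n$ is orthogonal to all of $\V(D_k)$. In particular $\langle v,\bar n\rangle=B(v_o,n)=0$ for every $v\in M$. It follows that
\[B(f,f)=B(g,g)+B(n,n)\geq\langle\bar g,\bar g\rangle=\langle\bar f,\bar f\rangle.\qedhere\]
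\end{proof}

\section{Going back and forth between the group and the Hecke algebra}

Let $G$ act geometrically on $\Delta$. We work with orthogonal representations, which are sufficient to test property~(T) and the Haagerup property; see \cite{BHV,CCJJV} for both notions.

Choose representatives $c_1,\dots,c_r$ for the orbits on chambers. Normalize the Haar measure so that the weights $p_i=1/\mathrm{vol}(G_{c_i})$ sum to one. For an orthogonal representation $\pi$ of $G$ on $H$, let $\M(\pi)$ be the space of equivariant maps $F\colon\Delta\to H$, with
\[\langle F,F'\rangle=\sum_ip_i\langle F(c_i),F'(c_i)\rangle.\]
The averaging operators make $\M(\pi)$ a Hilbert module. Indeed, since $G$ is unimodular,
\[q_s\langle F,A_sF'\rangle=\sum\frac{\langle F(c),F'(d)\rangle}{\mathrm{vol}(G_c\cap G_d)},\]
where the sum runs over the orbits of pairs $(c,d)$ with $\delta(c,d)=s$. This expression is symmetric in $F$ and $F'$.

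\begin{lemma}\label{lem:realization}
Every Hilbert module $M$ embeds, isometrically and $\He$-linearly, into $\M(\pi)$ for some orthogonal representation $\pi$ of $G$. The image $F_v$ of $v\in M$ satisfies
\[\langle F_v(c),F_v(d)\rangle=\langle v,A_{\delta(c,d)}v\rangle.\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:extension} we can form the Hausdorff completion $H$ of $(\V(\Delta),B)$. The group $G$ acts orthogonally on $H$, and continuously because chamber stabilizers are open. Put $F_v(c)=v_c$. This map is equivariant and satisfies the stated formula, so $v\mapsto F_v$ is isometric.

Let $x$ be an $s$-panel, let $c\in x$, and let $e$ be any chamber. With $u=\delta(e,\proj_xe)$ we have
\[\frac1{q_s+1}\sum_{d\in x}A_{\delta(e,d)}=A_uP_s=A_{\delta(e,c)}P_s.\]
So the average of the $v_d$ over $d\in x$ equals $(P_sv)_c$ in $H$. This says that $P_sF_v=F_{P_sv}$.
\end{proof}

\begin{remark}
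If $G$ is transitive on chambers, then $\M(\pi)$ is the space of vectors fixed by a chamber stabilizer. So every Hilbert module occurs among the Iwahori-fixed vectors of an orthogonal representation. This is the form in which the theorem of Barbasch and Moy is usually stated for $p$-adic groups.
\end{remark}

Let $\varepsilon(W,q)$ be the supremum of all $\varepsilon\geq0$ such that $L^2\geq\varepsilon L$ on every Hilbert module. By Lemma~\ref{lem:realization} we get the same number if we use only the modules $\M(\pi)$. So $\varepsilon(W,q)$ is the \emph{spectral gap} of the Laplacian for every group $G$ at once.

\begin{theorem}\label{thm:invariance}
Let $G$ act geometrically on $\Delta$. Whether $G$ has property~(T), and whether it has the Haagerup property, depends only on $(W,S)$ and the numbers $q_s$. More precisely:
\begin{enumerate}
\item $G$ has property~(T) if and only if $\varepsilon(W,q)>0$.
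\item $G$ has the Haagerup property if and only if there are unit vectors $v^{(k)}$ in Hilbert modules such that the functions $\varphi_k(w)=\langle v^{(k)},A_wv^{(k)}\rangle$ vanish at infinity on $W$ and converge pointwise to $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
There are finitely many orbits of pairs of adjacent chambers. So for $F\in\M(\pi)$ the number $\langle LF,F\rangle^{1/2}$ is comparable to $\max\|F(c)-F(d)\|$, taken over adjacent $c,d$, with constants independent of $\pi$. In particular $\ker L$ consists of the constant maps with an invariant value.

Suppose that $\pi$ has a sequence of almost invariant unit vectors $\xi_k$. Let $F_k\in\M(\pi)$ send $c_i$ to the average of $\xi_k$ over $G_{c_i}$. Then
\begin{equation}\label{eqn:almost}
\|F_k\|\to1\qquad\text{and}\qquad\langle LF_k,F_k\rangle\to0.
\end{equation}

\textbf{1)} If $\varepsilon(W,q)>0$, then Equation~\ref{eqn:almost} forces $\ker L\neq0$. So $\pi$ has a non-zero invariant vector, and $G$ has property~(T).

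Conversely, let $G$ have property~(T). There is a compact set $K\subset G$ such that, in every representation, the distance from a vector $\xi$ to the invariant vectors is at most a fixed multiple of $\sup_{g\in K}\|\pi(g)\xi-\xi\|$. Apply this to $\xi=F(c_1)$. The chambers $c_i$ and $gc_1$, $g\in K$, lie at bounded distance from $c_1$. Hence the distance from $F$ to $\ker L$ is at most a fixed multiple of $\langle LF,F\rangle^{1/2}$. This is a uniform spectral gap on all $\M(\pi)$, so $\varepsilon(W,q)>0$ by Lemma~\ref{lem:realization}.

\textbf{2)} Given the $\varphi_k$, Lemma~\ref{lem:realization} shows that the functions $g\mapsto\varphi_k(\delta(c_1,gc_1))$ are of positive type on $G$. They vanish at infinity and tend to $1$ uniformly on compact sets. So $G$ has the Haagerup property.

Conversely, let $\pi$ have almost invariant vectors and matrix coefficients that vanish at infinity. Put $v^{(k)}=F_k/\|F_k\|$. Then $\varphi_k\to1$ pointwise by Equation~\ref{eqn:almost}. The number $\langle F_k,A_wF_k\rangle$ is an average of coefficients $\langle F_k(c_i),\pi(g)F_k(c_j)\rangle$ with $\delta(c_i,gc_j)=w$. These $g$ leave every compact set as $\ell(w)\to\infty$, so $\varphi_k$ vanishes at infinity.
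\end{proof}

\section{A converse to the spectral criterion}\label{sec:converse}

We now use Theorem~\ref{thm:extension} for a module that is not positive definite.

\begin{proposition}\label{prp:lorentz}
Let $J\subset S$ be such that $m_{st}$ is even or infinite for all $s\in J$, $t\notin J$. Assume that $C_J$ is not positive definite and has at most one negative eigenvalue.
Then there is an unbounded function $k\colon W\to[1,\infty)$ such that the kernel $\log k(\delta(c,d))$ on $\Delta$ is conditionally of negative type.

If every proper subset of $S$ is spherical, then $k(w)\to\infty$ as $\ell(w)\to\infty$.
\end{proposition}

\begin{proof}
\textbf{The module.} Let $\mu\leq0$ be the smallest eigenvalue of $C_J$, with unit eigenvector $x$. Let $E=\R^J/\ker C_J$, with the form given by $C_J$, and let $f_s\in E$ be the images of the basis vectors.

If $\mu<0$, put $M=E$, $e_s=f_s$ and $\omega=|\mu|^{-1/2}\sum_sx_se_s$.

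If $\mu=0$, then $E$ is Euclidean and $\sum_sx_sf_s=0$. Put $M=E\oplus\R\nu\oplus\R\omega$, where $\nu$ and $\omega$ are orthogonal to $E$, $\langle\nu,\nu\rangle=0$ and $\langle\nu,\omega\rangle=\langle\omega,\omega\rangle=-1$. Put $e_s=f_s+x_s\nu$, so that $\sum_sx_se_s=\nu$.

In both cases the form on $M$ is Lorentzian, $\langle\omega,\omega\rangle=-1$, and the $e_s$ have Gram matrix $C_J$. By Lemma~\ref{lem:cosine}, $M$ is a locally positive Hermitian module. Define
\[k(w)=-\langle\omega,A_w\omega\rangle,\qquad N(v)=-\langle v,v\rangle.\]
Then $k(1)=1$ and $k(w^{-1})=k(w)$. Since $\omega^\perp$ is positive definite,
\begin{equation}\label{eqn:reverse}
N(v)\leq\langle v,\omega\rangle^2\qquad\text{for all }v\in M.
\end{equation}
The operator $A_s$ multiplies $e_s$ by $-q_s^{-1}$ and fixes $e_s^\perp$. So $N\geq N(v)$ on the whole segment from $v$ to $A_sv$, and
\begin{equation}\label{eqn:increment}
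N(A_sv)=N(v)+(1-q_s^{-2})\langle v,e_s\rangle^2.
\end{equation}
Thus $\omega$ is joined to $A_w\omega$ by a path on which $N\geq1$. By Equation~\ref{eqn:reverse} the function $\langle\cdot,\omega\rangle$ does not change sign on this path, and
\begin{equation}\label{eqn:k-lower}
k(w)\geq N(A_w\omega)^{1/2}\geq1.
\end{equation}

\textbf{Unboundedness.} Let $T=1-L/|S|$. This is the average of the $P_s$, so each power $T^j$ is a convex combination of the $A_w$.
If $\mu<0$, then $L\omega=\mu\omega$, and $-\langle\omega,T^j\omega\rangle=(1+|\mu|/|S|)^j$.
If $\mu=0$, then $L\omega=-\nu$ and $L\nu=0$, and $-\langle\omega,T^j\omega\rangle=1+j/|S|$.
In both cases $k$ is unbounded.

\textbf{Negative type.} Write $k(c,d)$ for $k(\delta(c,d))$ and fix a chamber $o$. Apply Theorem~\ref{thm:extension} to $f=\sum_ca_c\omega_c$, with finitely many non-zero $a_c\in\R$. Together with Equation~\ref{eqn:reverse} this gives
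\[-\sum_{c,d}a_ca_dk(c,d)\geq\langle\bar f,\bar f\rangle\geq-\Big(\sum_ca_ck(o,c)\Big)^2.\]
So the kernel
\[\tau(c,d)=1-\frac{k(c,d)}{k(c,o)\,k(o,d)}\]
is positive semidefinite. Its diagonal entries are less than $1$, so $|\tau|<1$. By Schur's product theorem the kernel
\[\sum_{j\geq1}\frac{\tau(c,d)^j}{j}=\log k(c,o)+\log k(o,d)-\log k(c,d)\]
is positive semidefinite as well. This says that $\log k$ is conditionally of negative type. (The last step is the argument of Faraut and Harzallah \cite{FH}.)

\textbf{Properness.} Let every proper subset of $S$ be spherical. Then $J=S$ by Lemma~\ref{lem:cosine}. There is a number $r_0$ such that any $r_0$ consecutive letters of a reduced word include all of $S$.
There is also a vector $u=\sum_sy_se_s$ with $|\langle A_w\omega,u\rangle|\geq1$ for all $w$. For $\mu<0$ take $u=\omega$. For $\mu=0$ take $u=\nu$, which is fixed by every $A_s$.

Let $w=s_r\cdots s_1$ be reduced. Put $v_0=\omega$, $v_j=A_{s_j}v_{j-1}$ and $a_j=\langle v_{j-1},e_{s_j}\rangle$. Consider a window of indices $i<j\leq i+r_0$, and let $\sigma$ be the sum of the $|a_j|$ over this window. We have $v_j-v_{j-1}=-(1+q_{s_j}^{-1})a_je_{s_j}$ and $|C_{st}|\leq1$. Since every $s$ occurs in the window, it follows that $|\langle v_i,e_s\rangle|\leq2\sigma$ for all $s$. Hence $1\leq|\langle v_i,u\rangle|\leq2\sigma\|y\|_1$. By Equation~\ref{eqn:increment},
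\[N(v_{i+r_0})-N(v_i)\geq\frac{3\sigma^2}{4r_0}\geq\frac{3}{16\,r_0\|y\|_1^2}.\]
So $N(A_w\omega)$ grows at least linearly in $\ell(w)$, and Equation~\ref{eqn:k-lower} finishes the proof.
\end{proof}

\begin{remark}
The form $B$ in this proof has exactly one negative direction, and the $\omega_c$ lie on one sheet of its hyperboloid. So $c\mapsto\omega_c$ is an equivariant map to a real hyperbolic space, with $\cosh\mathrm{dist}(\omega_c,\omega_d)=k(c,d)$. For trees, such maps were constructed by Burger--Iozzi--Monod \cite{BIM}.
\end{remark}

\begin{theorem}\label{thm:sharp}
Let $G$ act geometrically on $\Delta$. Assume that $C$ has at most one negative eigenvalue, which is automatic for $|S|\leq 5$, or that no $m_{st}$ with $s\neq t$ is odd. Then $G$ has property~(T) if and only if $C$ is positive definite.

For every $\Delta$ with positive definite $C$, the spectral gap $\varepsilon(W,q)$ equals the smallest eigenvalue of $C$.
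\end{theorem}

\begin{proof}
Let $C$ be positive definite, with smallest eigenvalue $\mu$. Then $\varepsilon(W,q)\geq\mu$ by Lemma~\ref{lem:cosine}, and $G$ has property~(T) by Theorem~\ref{thm:invariance}. The space $\R^S$ with the form $C$ is a Hilbert module on which $L$ acts by the matrix $C$. So $\varepsilon(W,q)=\mu$.

Now let $C$ not be positive definite. Under the first assumption put $J=S$. Under the second, let $J$ be minimal such that $C_J$ is not positive definite; then $C_J$ has at most one negative eigenvalue by interlacing. In both cases Proposition~\ref{prp:lorentz} applies. The function
\[\psi(g)=\log k(\delta(o,go))\]
is continuous and conditionally of negative type on $G$. The kernel $\sqrt{\log k}$ is a pseudometric on $\Delta$, it is unbounded, and every chamber lies at bounded distance from the orbit of $o$. So $\psi$ is unbounded, and $G$ does not have property~(T) \cite[Section 2.12]{BHV}.

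It remains to show that $|S|\geq6$ if $C$ has two negative eigenvalues. Since $C_K$ is positive semidefinite for $|K|\leq2$, it suffices to find two disjoint subsets $K$ for which $C_K$ has a negative eigenvalue. If the two eigenvalues come from different components of the diagram, take these components. Otherwise we may assume that the diagram is connected. By the Perron--Frobenius theorem, an eigenvector $x$ for the second smallest eigenvalue $\mu'<0$ has non-zero positive and negative parts $x_\pm$. The off-diagonal entries of $C$ are non-positive, so $x_\pm^{\mathsf T}Cx_\pm\leq\mu'\|x_\pm\|^2<0$. Take the supports of $x_+$ and $x_-$.
\end{proof}

The second paragraph of this proof used only that $G$ has finitely many orbits on chambers and open stabilizers. So the negative conclusion also holds for discrete groups with infinite stabilizers.

\section{Application to Kac--Moody groups}

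Let $(a_{st})_{s,t\in S}$ be a generalized Cartan matrix that is $2$-spherical, meaning that $a_{st}a_{ts}\leq3$ for $s\neq t$. Let $\Lambda$ be the associated split simply connected Kac--Moody group over $\F_q$ \cite{T}.
It acts chamber-transitively, with finite kernel, on two buildings $\Delta_\pm$ with all $q_s=q$. The closures $G_\pm$ of its images in $\Aut(\Delta_\pm)$ are generated by compact subgroups. Hence they are unimodular and act geometrically.
If $q\geq|S|$, then the image of $\Lambda$ in $G_+\times G_-$ is a lattice \cite{R,CG}.

Let $\theta_1\geq\theta_2\geq\cdots$ be the eigenvalues of the symmetric matrix with zero diagonal and off-diagonal entries $\sqrt{a_{st}a_{ts}}$. In the simply laced case this is the adjacency matrix of the diagram. Equation~\ref{eqn:lambda} becomes
\[\lambda_{st}=\frac{\sqrt{a_{st}a_{ts}}}{\sqrt q+1/\sqrt q}.\]
Assume that $\theta_2\leq\sqrt q+1/\sqrt q$, or that no $a_{st}a_{ts}$ equals $1$. Then Theorem~\ref{thm:sharp} says that
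\begin{equation}\label{eqn:threshold}
G_\pm\text{ has property~(T)}\quad\Longleftrightarrow\quad\theta_1<\sqrt q+1/\sqrt q.
\end{equation}
If this inequality fails, then $\Lambda$ does not have property~(T) either, since it has dense image in $G_+$. If it holds and $q\geq|S|$, then $\Lambda$ inherits property~(T) from $G_+\times G_-$.

\begin{theorem}\label{thm:complete-graph}
Let $n\geq 4$. The split Kac--Moody group over $\F_q$ whose diagram is the complete graph on $n$ vertices has property~(T) if and only if $q\geq (n-1)^2-2$.
\end{theorem}

\begin{proof}
Here $\theta_1=n-1$ and $\theta_2=-1$. The inequality in Equation~\ref{eqn:threshold} reads $(n-1)^2<q+2+1/q$. For integers $q\geq2$ this is equivalent to $q\geq(n-1)^2-2$. For $n\geq4$ it implies $q\geq n$.
\end{proof}

\begin{example}
Let $n=4$. Then $\Lambda$ has property~(T) exactly for $q\geq7$. For $q=5$ it is finitely presented \cite{AM} and simple modulo its finite center \cite{CR}. Every proper subdiagram is spherical or of type $\tilde A_2$, and yet $\Lambda$ acts with unbounded orbits on a real hyperbolic space.
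\end{example}

\begin{example}
Let the diagram be a star with $d\geq2$ leaves. Then $\theta_1=\sqrt d$ and $\theta_2=0$. So $G_\pm$ has property~(T) exactly for $d\leq q+2$.
\end{example}

\begin{remark}
The group generated by the real root subgroups over $\mathbb Z$ surjects onto the group over $\F_2$. So it fails property~(T) for complete graphs on at least four vertices and for stars with at least five leaves. In particular, the property~(T) theorem of Ershov--Rall--Zhang \cite{ERZ} for Kac--Moody groups over rings does need a restriction on small finite quotients of the ring.
\end{remark}

\section{Application to hyperbolic buildings}\label{sec:hyperbolic}

Suppose that $W$ is infinite and that every proper subset of $S$ is spherical. For $|S|\geq3$ these are the buildings whose chambers are compact Euclidean or hyperbolic simplices. In the hyperbolic case, their cocompact lattices are word hyperbolic groups.

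\begin{theorem}\label{thm:dichotomy}
Let $\Delta$ be such a building and let $G$ act geometrically on it. If $\det C>0$, then $G$ has property~(T). If $\det C\leq0$, then $G$ has the Haagerup property.
\end{theorem}

\begin{proof}
All proper principal submatrices of $C$ are positive definite by Lemma~\ref{lem:cosine}. So $C$ has at most one non-positive eigenvalue, and it is positive definite exactly when $\det C>0$. In that case Theorem~\ref{thm:sharp} applies. Otherwise Proposition~\ref{prp:lorentz} shows that $g\mapsto\log k(\delta(o,go))$ is a proper function conditionally of negative type on $G$.
\end{proof}

\begin{example}
In rank three, $\det C>0$ means that the three angles $\arccos\lambda_{st}$ have sum greater than $\pi$. If all $q_s$ equal $q$, then property~(T) holds exactly in the following ranges, and the Haagerup property holds for all smaller $q$.
\[
\begin{array}{c|cccc}
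\text{type}&(3,3,4)&(2,4,6)&(4,4,4)&(6,6,6)\\\hline
\text{property~(T)}&q\geq3&q\geq3&q\geq6&q\geq10
\end{array}
\]
For instance, the hyperbolic groups of Kangaslampi and Vdovina \cite{KV} have finite index subgroups that act geometrically on buildings of type $(4,4,4)$ with $q=2$. So all of them have the Haagerup property.
\end{example}

Theorem~\ref{thm:sharp} leaves open the diagrams of rank at least six that have an odd label and whose cosine matrix has two or more negative eigenvalues. Theorem~\ref{thm:extension} still applies to the reflection module there. But it yields a form with several negative directions, and such a form is no obstruction to property~(T). By Theorem~\ref{thm:invariance}, what remains is a problem about the Hecke algebra alone.

\begin{question}\label{q:open}
Is there a thick building whose cosine matrix is not positive definite and for which $\varepsilon(W,q)>0$?
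\end{question}

\end{document}
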